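\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dfn}{\coloneqq}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}
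\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Resonances of trigonometric Anosov diffeomorphisms]{Infinitely many resonances and spectral rigidity for trigonometric Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Anosov diffeomorphisms of the torus which differ from a linear automorphism by a trigonometric polynomial. On the $2$-torus, every orientation preserving map of this kind has infinitely many Ruelle resonances, with countably many exceptions up to translation, and every isospectral analytic deformation within this class is trivial. In every dimension, almost every such map is determined among all of them by its resonances, up to affine conjugacy. The proofs apply the Ax--Schanuel theorem to the periodic points.
\end{abstract}

\maketitle

\section{Introduction}

The dynamical determinant of a real analytic Anosov diffeomorphism $T$ of the torus $\T^d$ is the entire function given near $z=0$ by
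\begin{equation}\label{e:DET}
d_T(z)\dfn\exp\Big(-\sum_{n=1}^\infty\frac{z^n}{n}\,t_n(T)\Big),\qquad
t_n(T)\dfn\sum_{T^nx=x}\left|\det\left(1-\D_xT^n\right)\right|^{-1}.
\end{equation}
As in \cite{Adam}, its zeroes, counted with multiplicity, are called the Ruelle resonances of $T$. Their inverses are the non-zero eigenvalues of the Koopman and the transfer operator on suitable anisotropic spaces. A hyperbolic automorphism $M$ has the single resonance $1$. Two questions arise. Which maps $M+\psi$ have infinitely many resonances? Do the resonances determine the map?

We study both questions when $\psi$ is a trigonometric polynomial, not necessarily small. These maps are $C^\infty$-dense among the Anosov diffeomorphisms of $\T^d$. They include the standard perturbed cat map
\begin{equation}\label{e:CAT}
(x_1,x_2)\mapsto\left(2x_1+x_2+\epsilon\sin2\pi x_1,\ x_1+x_2+\epsilon\sin 2\pi x_1\right),\qquad |2\pi\epsilon|<1.
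\end{equation}
Let $M\in\mathrm{SL}_2(\Z)$ and bound the degree of $\psi$. Theorem \ref{t:INF} says that the maps with at most $N$ resonances are \emph{isolated}, up to conjugation by translations. Hence all maps have infinitely many resonances, apart from countably many translation classes. In particular this holds for \eqref{e:CAT} for all but countably many $\epsilon$. It also follows that \emph{every} small non-constant $\psi$ of bounded degree creates non-trivial resonances (Corollary \ref{c:PERT}). Theorem \ref{t:HEAR} says that isospectral maps are isolated in the same sense. It says moreover that, in every dimension and every degree, \emph{almost every map $M+\psi$ is determined by its resonances up to an affine conjugacy}, among all maps $M'+\psi'$ of any degree on the same torus.

Dynamical determinants of real analytic Anosov maps were studied by Rugh \cite{Rugh} and, close to a linear map, by Faure and Roy \cite{FR}. Adam \cite{Adam}, following an idea of Naud, expanded $t_1(M+\epsilon\psi)$ to first order in $\epsilon$. He obtained a non-trivial resonance for $\psi$ outside a hyperplane and small $\epsilon\ne0$. Infinite sequences of resonances were computed for maps built from Blaschke products by Slipantschuk, Bandtlow and Just \cite{SBJ1,SBJ2}, and by Pollicott and Sewell \cite{PS}. J\'ez\'equel \cite{Jez} proved that there are $O((\log R)^d)$ resonances of modulus at most $R$. Combining the Blaschke examples with the potential theoretic method of Bandtlow and Naud \cite{BN}, he showed that this exponent is attained on a dense set of real analytic Anosov diffeomorphisms of $\T^2$. That method needs a family passing through a map already known to have many resonances, so it does not apply to a prescribed family such as \eqref{e:CAT}. The leading resonances of perturbed cat maps have been computed numerically, see e.g.\ \cite{BA}. To our knowledge it was not known that \eqref{e:CAT} has infinitely many resonances for any value of $\epsilon$.

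We know of no earlier result recovering an Anosov diffeomorphism from its resonances. The closest results concern the multipliers of periodic orbits. They are due to McMullen \cite{McM} and Ji and Xie \cite{JX} for rational maps, to Cantat and Dujardin \cite{CD} for H\'enon maps, and to Drach and Kaloshin \cite{DK} for expanding circle maps. There, one number is given for each periodic orbit. The resonances provide only one number $t_n$ for each period.

Like Adam, we follow the periodic points in \eqref{e:DET} as analytic functions of a parameter. They solve equations which mix these functions with their exponentials, and the theorem of Ax \cite{Ax} controls the algebraic relations between such functions. In Section \ref{s:GERMS}, we use it to separate the contributions of different orbits to $t_n$. In Section \ref{s:RIGID}, we show that the traces $t_n$ of a non-trivial family generate a field of infinite transcendence degree. The existence of infinitely many resonances follows in Section \ref{s:INF}. In Section \ref{s:HEAR}, we recover a generic map from its traces. The Appendix contains two lemmas on maps of the $2$-torus.

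\section{Periodic points as analytic germs}\label{s:GERMS}

Let $d\ge2$. We put $\T^d\dfn\R^d/\Z^d$ and $e(t)\dfn\exp(2\pi it)$, and we write $\be_1,\dots,\be_d$ for the standard basis of $\Z^d$. The \emph{frequencies} of a finite sum $\sum_kc_ke(k\cdot x)$ are the $k\ne0$ with $c_k\neq0$. For an integer $r\ge1$, let $\cP_r$ be the real vector space of the maps
\[
\psi\colon\R^d\to\R^d,\qquad \psi(x)=\sum_{k\in\Z^d,\ |k|_\infty\le r}c_k\,e(k\cdot x),\qquad c_{-k}=\overline{c_k}\in\CC^d .
\]

\begin{definition}[Trigonometric Anosov diffeomorphisms]\label{d:TRIG}
Let $M\in\mathrm{GL}_d(\Z)$ be hyperbolic. We denote by $\cA_{M,r}$ the open set of those $\psi\in\cP_r$ for which $T=M+\psi$ induces an Anosov diffeomorphism of $\T^d$. Such a diffeomorphism is called \emph{trigonometric}. It is called \emph{admissible} if
\begin{enumerate}
\item $d=2$ and $\det M=1$, or
\item the frequencies of $x\mapsto\det\D_xT$ span $\R^d$.
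\end{enumerate}
Two maps lie in the same \emph{translation class} if they are conjugate by a translation of $\T^d$.
\end{definition}

Admissibility is an open condition in $\cA_{M,r}$. We use the same letter for $M+\psi$ and for the induced map of the torus. By \cite{Man}, $T$ is topologically conjugate to $M$. So its periodic points are countable and dense, and every large integer is a minimal period. By \cite[Theorem 4]{Jez}, we have
\[
|d_T(z)|\le C\exp\big(C(\log(1+|z|))^{d+1}\big).
\]
Thus $d_T$ has order zero, and $d_T(0)=1$. Hadamard's factorization theorem gives two consequences.
\begin{itemize}
\item The map $T$ has at most $N$ resonances if and only if $d_T$ is a polynomial of degree at most $N$.
\item Two maps have the same resonances if and only if all their traces $t_n$ agree.
\end{itemize}

By a \emph{family} we mean $T_s=M+\psi_s$, where $s\mapsto\psi_s\in\cA_{M,r}$ is real analytic near $0\in\R^p$. We write $T\dfn T_0$.

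\begin{lemma}[Analytic conjugacy]\label{l:CONJ}
There are a polydisc $\Omega\subset\CC^p$ around $0$ and a holomorphic map $\Omega\ni s\mapsto u_s\in C^0(\T^d,\CC^d)$ with $u_0=0$ and
\begin{equation}\label{e:CONJ}
u_s(Tx)-Mu_s(x)=\psi_s(x+u_s(x))-\psi_0(x).
\end{equation}
For real $s\in\Omega$, the map $h_s\dfn\mathrm{id}+u_s$ is a homeomorphism of $\T^d$ and $h_s\circ T=T_s\circ h_s$.
\end{lemma}

\begin{proof}
This is classical, compare \cite{LMM}. Equation \eqref{e:CONJ} is holomorphic in $(s,u)$. Its linearization in $u$ at $(0,0)$ is $w\mapsto w\circ T-\D T\,w$, which is invertible on $C^0$ because $T$ is Anosov. The Implicit Function Theorem gives a unique small solution. For small real $s$, the conjugacy given by structural stability is such a solution.
\end{proof}

Let $\cG$ be the field of germs of meromorphic functions at $0\in\CC^p$. It carries the conjugation $\bar f(s)\dfn\overline{f(\bar s)}$, and we call $f$ \emph{real} if $\bar f=f$. Let $\cO\subset\cG$ be the space of real holomorphic germs vanishing at $0$. We write $u(x)\in\cO^d$ for the germ of $s\mapsto u_s(x)$, and $h(x)\dfn x+u(x)$. The coefficients $c_k$ of $\psi_s$ and the traces $t_n=t_n(T_s)$ are also seen as germs. We have
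\begin{equation}\label{e:TRACE}
t_n=\sum_{T^nx=x}\frac1{\Delta_n(x)},\qquad \Delta_n(x)\dfn\pm\det\left(1-\D_{h(x)}T_s^n\right),
\end{equation}
where the sign makes the real germ $\Delta_n(x)$ positive at $s=0$.

We recall the Ax--Schanuel theorem \cite[Theorem 3]{Ax}. Let $v_1,\dots,v_m$ be holomorphic germs which are $\Q$-linearly independent modulo constants, and let $\rho$ be the rank of their Jacobian matrix over $\cG$. Then the $v_j$ and $e(v_j)$ generate a field of transcendence degree at least $m+\rho$ over $\CC$. Some $p-\rho$ of the coordinates $s_i$ have differentials which are independent modulo the $\mathrm dv_j$. These coordinates are algebraically independent over that field. Hence, for $\Q$-linearly independent $v_1,\dots,v_m\in\cO$,
\begin{equation}\label{e:AX}
\trdeg_\CC\CC\big(s_1,\dots,s_p,\,v_1,\dots,v_m,\,e(v_1),\dots,e(v_m)\big)\ge m+p .
\end{equation}

The next lemma confines all unexpected algebraic relations to a finite dimensional space. Its proof is the minimal predimension argument from the model theory of exponential fields \cite{Zil,Kir}, which goes back to Hrushovski.

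\begin{lemma}[A base field]\label{l:BASE}
Let $\CC\subset F_0\subset\cG$ be a conjugation invariant field of finite transcendence degree over $\CC$. There are a finite dimensional $\Q$-subspace $V_0\subset\cO$ and a conjugation invariant field $F\supset F_0\cup V_0\cup e(V_0)$, algebraically closed in $\cG$, with the following property. If $U\subset\cO$ is a finite dimensional $\Q$-subspace and
\begin{equation}\label{e:CLOSED}
U\subset F(e(U)),
\end{equation}
then germs $e(v)$, with $v\in U$ in distinct classes modulo $V_0$, are linearly independent over $F$.
\end{lemma}

\begin{proof}
For finite dimensional $\Q$-subspaces $U\subset\cO$, the integer
\[
\delta(U)\dfn\trdeg_\CC F_0(U,e(U))-\dim_\Q U
\]
is non-negative by the theorem of Ax. Let $V_0$ minimize $\delta$, and let $F$ be the algebraic closure of $F_0(V_0,e(V_0))$ in $\cG$.

Let $U$ satisfy \eqref{e:CLOSED} and put $m\dfn\dim(U+V_0)/V_0$. The inequality $\delta(U+V_0)\ge\delta(V_0)$ says that $F(U,e(U))=F(e(U))$ has transcendence degree at least $m$ over $F$. Given finitely many elements of $U$, choose a basis $v_1,\dots,v_m$ of $U+V_0$ modulo $V_0$ so that they lie in $V_0+\sum_j\Z v_j$. The field $F(e(U))$ is algebraic over $F(e(v_1),\dots,e(v_m))$. So the $e(v_j)$ are algebraically independent over $F$, and distinct Laurent monomials in them are linearly independent.
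\end{proof}

We apply the lemma to two kinds of subspaces. First, \eqref{e:CLOSED} holds trivially if $U\subset F\cap\cO$. Second, suppose that $F_0$ contains the entries of all $c_k$. Let $T^nx=x$, put $x_i\dfn T^ix$, and write $\hat x\dfn(x_i)_{i\in\Z/n}$ and $\hat u\dfn(u(x_i))_{i\in\Z/n}$. For $Y\in(\R^d)^{\Z/n}$ we set
\[
AY\dfn(Y_{i+1}-MY_i)_i\qquad\text{and}\qquad\Psi_s(Y)\dfn(\psi_s(Y_i))_i .
\]
Then \eqref{e:CONJ} reads
\begin{equation}\label{e:ORBIT}
A\hat u=\Psi_s(\hat x+\hat u)-\Psi_0(\hat x).
\end{equation}
The integer matrix $A$ is invertible over $\Q$ since $M$ is hyperbolic. Hence \eqref{e:CLOSED} holds for the span of the coordinates of $\hat u$, and for finite sums of such spans.

Let $V$ be the $\Q$-span of $V_0$ and of the coordinates of $u(x)$ for all periodic $x$. (In Section \ref{s:HEAR} we include the periodic points of two families.) Let $\cR$ be the $F$-linear span of $e(V)$. By Lemma \ref{l:BASE}, this ring is a direct sum
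\[
\cR=\bigoplus_{v\in V/V_0}F\,e(v).
\]
It contains every $\Delta_n(x)$. The \emph{support} of $f\in\cR$ is the set of classes in which $f$ has a non-zero component. We denote its $\Q$-span by $E(f)\subset V/V_0$. Thus $E(f)=0$ if and only if $f\in F$.

For a $\Q$-linear map $\ell\colon V/V_0\to\R$, let $\deg_\ell f$ be the maximum of $\ell$ on the support of $f$, with $\deg_\ell0\dfn-\infty$. Since $\cR\subset\cG$ has no zero divisors, we have
\[
\deg_\ell(fg)=\deg_\ell f+\deg_\ell g,\qquad \deg_\ell(f+g)\le\max\{\deg_\ell f,\deg_\ell g\},
\]
and $\deg_\ell$ extends with these properties to the field of fractions. As $V$ has countable dimension, every subspace of $V/V_0$ is the kernel of some $\ell$. Finally, $\overline{e(v)}=e(-v)$, so real elements have symmetric support. Hence, for real $f\ne0$ in $\cR$,
\begin{equation}\label{e:REAL}
\deg_\ell f\ge0,\quad\text{with equality if and only if }E(f)\subset\ker\ell .
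\end{equation}

\begin{lemma}[Separation of orbits]\label{l:SEP}
Let $f_1,\dots,f_m\in\cR$ be real and non-zero, and let $a_1,\dots,a_m\in\CC$. If $\sum_ja_j/f_j\in F$, then for every finite dimensional subspace $E\ne0$ of $V/V_0$ we have
\[
\sum_{j\colon E(f_j)=E}\frac{a_j}{f_j}=0 .
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the full sum. For any subspace $E$, let $\sigma(E)$ be the sum over those $j$ with $E(f_j)\subset E$. Choose $\ell$ with kernel $E$. By \eqref{e:REAL}, each term of $\sigma-\sigma(E)$ has negative degree. On the other hand, $\sigma-\sigma(E)$ lies in the field of fractions of the ring $\{f\in\cR\mid E(f)\subset E\}$, where all non-zero elements have degree $0$. Thus $\sigma(E)=\sigma$ for every $E$. In particular $\sigma(E)-\sigma(0)=0$, and the claim follows by induction on $\dim E$.
\end{proof}

\section{The traces of a non-trivial family are transcendental}\label{s:RIGID}

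\begin{theorem}[Transcendence of the traces]\label{t:RIGID}
Let $T_s$ be a family such that $T_0$ is admissible. Suppose that the germs $t_n$, $n\ge1$, generate a field of finite transcendence degree over $\CC$. Then $h_s$ is a translation for all small real $s$.
\end{theorem}

Throughout this section we make the assumptions of the theorem. We apply Lemma \ref{l:BASE} to the field $F_0$ generated over $\CC$ by the $t_n$ and the entries of the $c_k$. We fix an injective $\ell$ and write $\deg\dfn\deg_\ell$. We put $J(y)\dfn\det\D_yT_s$, a trigonometric polynomial with coefficients $J_k\in F$. Let $S$ and $S_J$ be the sets of frequencies of $\psi_s$ and of $J$, the coefficients being seen as germs. Note that $S_J$ lies in the span of $S$. We abbreviate
\[
\varphi(x)\dfn\psi_s(h(x))-\psi_0(x)=u(Tx)-Mu(x).
\]
If $S_J$ does not span $\R^d$, then $d=2$ and $\det M=1$ by admissibility. In this case $M+M^{-1}=\tr M$, and therefore
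\begin{equation}\label{e:CH}
u(T^2x)-(\tr M)\,u(Tx)+u(x)=\varphi(Tx)-M^{-1}\varphi(x).
\end{equation}
For $d=2$ we write $(k_1,k_2)^\perp\dfn(-k_2,k_1)$. Since $M$ has no rational eigenvector,
\begin{equation}\label{e:IRR}
k\cdot Mk^\perp\ne0\qquad\text{for all }k\in\Z^2\setminus\{0\}.
\end{equation}

The proof has three steps. In Lemma \ref{l:MULT}, the positivity of the terms in \eqref{e:TRACE} shows that each of them lies in $F$. In Proposition \ref{p:MOTION}, we deduce that the motion of the points is defined over $F$ as well. Lemma \ref{l:BAIRE} then allows us to conclude that this motion does not depend on the point.

\begin{lemma}[Multipliers lie in the base field]\label{l:MULT}
Let $T^nx=x$ and $B\dfn\D_{h(x)}T_s^n$. Then $\det(1-B)\in F$ and $J(h(x))\in F$. If $d=2$, then also $\tr B\in F$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{l:SEP} to \eqref{e:TRACE}. All terms are positive at $s=0$, so no non-empty partial sum vanishes. Hence $E(\Delta_n(x))=0$. The same holds for all multiples of $n$, so
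\[
a_j\dfn\det(1-B^j)\in F\qquad\text{for all }j\ge1 .
\]
The sequence $a_j=\sum_m(-1)^m\tr\big((\Lambda^mB)^j\big)$ satisfies a non-trivial linear recurrence over $\cG$. The coefficients of such a recurrence solve a linear system defined over $F$. So there is a non-zero polynomial $q=\sum_iq_iX^i\in F[X]$ with $\sum_iq_ia_{i+j}=0$ for all $j\ge1$.

Fix a small real $s$ at which the $q_i$ are holomorphic. Then $a_j=\sum_I(-1)^{|I|}\mu_I^j$, where $\mu_I$ runs through the products of subfamilies of the eigenvalues of $B$. Therefore $q(\mu_I)=0$ whenever the value $\mu_I$ occurs for only one $I$. This is the case for the product $\mu^+$ of the unstable eigenvalues and the product $\mu^-$ of the stable ones, which have strictly the largest and the smallest modulus. Both depend analytically on $s$. So the germs $\mu^\pm$ are algebraic over $F$, and they lie in $F$. Hence
\[
\prod_{i=0}^{n-1}J(h(T^ix))=\det B=\mu^+\mu^-\in F .
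\]
By \eqref{e:REAL}, the factors have non-negative degrees. These add up to $0$, so each factor lies in $F$. For $d=2$ we have $\tr B=1+\det B-\det(1-B)$.
\end{proof}

\begin{proposition}[The motion lies in the base field]\label{p:MOTION}
For all $k\in S$ and all $x\in\T^d$ we have $k\cdot u(x)\in F$.
\end{proposition}

\begin{proof}
Let $W\subset F$ be the real span of $V_0$. The holomorphic functions on $\Omega$ whose germs lie in $W$ form a finite dimensional space. So the set of $x$ with $k\cdot u(x)\in W$ is closed. It is thus enough to find a dense set of periodic points $x$ with $k\cdot u(x)\in V_0$ for all $k\in S$. We may assume $S\neq\emptyset$, and we distinguish three cases.

\smallskip
\emph{Case 1: $S_J$ spans $\R^d$.} Let $x$ be periodic with $u(x)\notin V_0^d$. Then $k_0\cdot u(x)\notin V_0$ for some $k_0\in S_J$. By Lemma \ref{l:MULT}, the component of $J(h(x))$ in the class of $k_0\cdot u(x)$ vanishes. That is,
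\[
\sum_{k\in I}J_k\,e(k\cdot h(x))=0
\]
for some non-empty $I\subset S_J$. This identity holds on all of $\Omega$. Fix a real $s_1\in\Omega$ with $J_k(s_1)\ne0$ for all $k\in S_J$. Then $h_{s_1}(x)$ is a zero of one of finitely many non-zero trigonometric polynomials, which do not depend on $x$. Their zeroes form a closed nowhere dense set. Since $h_{s_1}$ is a homeomorphism, the periodic points with $u(x)\in V_0^d$ are dense.

\smallskip
In the other two cases $d=2$ and $\det M=1$. We use Lemma \ref{l:TOP} at the real parameters $s$ where no $c_k$, $k\in S$, vanishes. These parameters are dense, so the conclusions of that lemma hold for the germs.

\smallskip
\emph{Case 2: $\emptyset\ne S_J\subset\Z\kappa$ with $\kappa\in\Z^2$ primitive.} Let $x$ be periodic. If $\kappa\cdot u(x)\notin V_0$, then the terms of $J(h(x))$ lie in distinct classes, contrary to Lemma \ref{l:MULT}. So $\kappa\cdot u(x)\in V_0$ for all periodic $x$. If $S\subset\Z\kappa$, we are done.

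Otherwise $q\dfn\max_{k\in S}k\cdot\kappa^\perp>0$. By Lemma \ref{l:TOP}\,(i), the maximum is attained at a single $k\in S$, and $c_{k}$ and $c_{-k}$ are non-zero multiples of $Mk^\perp$. Along a periodic orbit $(x_i)_{i\in\Z/n}$, applying $\ell$ to each coordinate gives $\ell(u(x_i))=\tau_i\kappa^\perp$ with $\tau_i\in\R$. We claim that all $\tau_i$ vanish.

Suppose that $\tau_i\ne0$. As $\kappa\cdot k^\perp\ne0$, we have
\[
\deg\left(\kappa\cdot M^{-1}\varphi(x_i)\right)=q|\tau_i|,\qquad\text{while}\qquad\deg\left(\kappa\cdot\varphi(x_{i+1})\right)\le q|\tau_{i+1}| .
\]
By \eqref{e:CH}, these two germs differ by an element of $V_0\subset F$. Hence $\tau_{i+1}\ne0$, and so no $\tau_i$ vanishes. For each $i$ we can then write
\[
\D_{h(x_i)}T_s=g_i\,(Mk^\perp)k^{\mathsf T}+\left(\text{a matrix with entries of degree}<q|\tau_i|\right),
\]
where $\deg g_i=q|\tau_i|$. The trace of the product of these matrices has the leading term $(k\cdot Mk^\perp)^n\prod_ig_i$. By \eqref{e:IRR} it has positive degree, which contradicts Lemma \ref{l:MULT}. The claim follows, and it means that $u(x_i)\in V_0^2$.

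\smallskip
\emph{Case 3: $S_J=\emptyset$.} By Lemma \ref{l:TOP}\,(ii), we have $S\subset\Z\kappa$ for a primitive $\kappa$, and
\[
\D_yT_s=M+g(\kappa\cdot y)\,(M\kappa^\perp)\kappa^{\mathsf T}
\]
for a non-constant real trigonometric polynomial $g$ with coefficients in $F$. Let $(x_i)_{i\in\Z/n}$ be a periodic orbit, and suppose that $I\dfn\{i\mid\kappa\cdot u(x_i)\notin V_0\}$ is not empty. The germ $g_i\dfn g(\kappa\cdot h(x_i))$ has positive degree for $i\in I$, and it lies in $F$ for $i\notin I$. Expanding the product, we get
\[
\tr\D_{h(x_0)}T_s^n=\sum_{I'\subset I}b_{I'}\prod_{i\in I'}g_i,\qquad b_{I'}\in F .
\]
The coefficient $b_I$ is the product, over cyclically consecutive elements $i$, $i+j$ of $I$ with $1\le j\le n$, of the germs
\[
\kappa\cdot\D_{h(x_{i+1})}T_s^{\,j-1}M\kappa^\perp=\kappa\cdot\D_{h(x_i)}T_s^{\,j}\,\kappa^\perp .
\]
By Lemma \ref{l:TWIST}, none of them vanishes at $s=0$. So the trace has degree $\sum_{i\in I}\deg g_i>0$, again contradicting Lemma \ref{l:MULT}. Thus $I$ is empty.
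\end{proof}

\begin{lemma}[Local constancy]\label{l:BAIRE}
Let $w\colon\T^d\to(F\cap\cO)^d$ be a map whose components have the form $k\cdot u\circ T^j$. Let $\Phi\colon\T^d\to\T^d$ be a local diffeomorphism, and let $P(\xi)=\sum_kp_ke(k\cdot\xi)$ be a trigonometric polynomial with coefficients in $F$. Suppose that
\[
P(\Phi(x)+w(x))\in F\qquad\text{for all }x\in\T^d .
\]
Then there is an open dense set on which $k\cdot w$ is locally constant for every frequency $k$ of $P$.
\end{lemma}

\begin{proof}
For a non-empty open set $O$, let $\Gamma(O)$ be the group of those $k\in\Z^d$ for which $k\cdot w$ is constant on $O$ with value in $V_0$. It is the set of integer points of a rational subspace, and it can only grow when $O$ shrinks. So every non-empty open set contains an $O$ for which $\Gamma\dfn\Gamma(O)$ does not change under further shrinking. It suffices to show that all frequencies of $P$ lie in such a $\Gamma$.

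For $k\notin\Gamma$ and $v\in V_0$, the set $\{x\in O\mid k\cdot w(x)=v\}$ is closed in $O$ and has empty interior. Since $V_0$ is countable, Baire's theorem gives a dense set of $x\in O$ for which $k\cdot w(x)\in V_0$ holds exactly when $k\in\Gamma$. Let $k_0\notin\Gamma$. For such $x$, Lemma \ref{l:BASE}, applied to the span of the components of $w(x)$, yields
\[
\sum_{k\in k_0+\Gamma}p_k\,e\big((k-k_0)\cdot w(x)\big)\,e(k\cdot\Phi(x))=0 .
\]
The germs $p_k\,e((k-k_0)\cdot w(x))$ do not depend on $x\in O$. Distinct characters are linearly independent on any dense subset of the open set $\Phi(O)$. Hence $p_{k_0}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:RIGID}]
We claim that there is an open dense set on which $\varphi$ and all $k\cdot u$, $k\in S$, are locally constant. This is clear if $S=\emptyset$.

Suppose that $S$ spans $\R^d$. By Proposition \ref{p:MOTION}, both $u$ and $\varphi=u\circ T-Mu$ take values in $F^d$. We apply Lemma \ref{l:BAIRE} with $w=u$ and $\Phi=\mathrm{id}$ to each component of $\psi_s$. It shows that $u$ is locally constant on an open dense set. Then so is $\varphi$.

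In the remaining case $d=2$, $\det M=1$, and $\psi_s(x)=\chi_s(\kappa\cdot x)$ with $\kappa$ primitive and $\chi_s$ not constant. We put
\begin{gather*}
\Phi(x)\dfn(\kappa\cdot x,\ \kappa\cdot Tx),\qquad w(x)\dfn(\kappa\cdot u(x),\ \kappa\cdot u(Tx)),\\
P(\xi_1,\xi_2)\dfn\kappa\cdot\chi_s(\xi_2)-\kappa\cdot M^{-1}\chi_s(\xi_1).
\end{gather*}
Since $\D T\kappa^\perp=M\kappa^\perp$, the map $\Phi$ is a local diffeomorphism by \eqref{e:IRR}. The linear forms $y\mapsto\kappa\cdot y$ and $y\mapsto\kappa\cdot M^{-1}y$ are independent, so $P$ is not constant. Proposition \ref{p:MOTION} and \eqref{e:CH} give the hypotheses of Lemma \ref{l:BAIRE}. So one of $\kappa\cdot u$ and $\kappa\cdot u\circ T$ is locally constant on an open dense set, and then this holds for every $\kappa\cdot u\circ T^j$. Consider a small open set on which $\kappa\cdot u\circ T^j$ is constant for $j=0,1,2$. There, $\kappa\cdot M^{-1}\varphi(x)$ depends only on the first coordinate of $\Phi(x)$, and $\kappa\cdot\varphi(Tx)$ only on the second. By \eqref{e:CH} their difference is constant, so both are locally constant. Hence $\kappa\cdot M^{-1}\varphi$ and $\kappa\cdot\varphi$ are locally constant on an open dense set. This proves the claim.

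Let $x_0$ lie in the open dense set of the claim. For $x$ near $x_0$, the trigonometric polynomial $\psi_s(x+u(x_0))-\psi_0(x)$ equals $\varphi(x)$, and so it is constant in $x$. That is,
\[
c_k(s)\,e(k\cdot u_s(x_0))=c_k(0)\qquad\text{for all }k\ne0 .
\]
By continuity this holds for every $x_0\in\T^d$. Therefore $\varphi$ does not depend on $x$. The bounded function $\tilde u\dfn u_s-(1-M)^{-1}\varphi$ then satisfies $\tilde u\circ T^n=M^n\tilde u$ for all $n\in\Z$. Since $M$ is hyperbolic, $\tilde u=0$. So $u_s$ is constant.
\end{proof}

\section{Infinitely many resonances}\label{s:INF}

\begin{theorem}[Infinitely many Ruelle resonances]\label{t:INF}
Let $M\in\mathrm{GL}_d(\Z)$ be hyperbolic, let $r,N\ge1$, and let $\mathcal C\subset\cA_{M,r}$ be a compact set of admissible maps. Then the maps in $\mathcal C$ with at most $N$ resonances lie in finitely many translation classes.

In particular, outside countably many translation classes, every admissible trigonometric Anosov diffeomorphism has infinitely many resonances. This applies to all orientation preserving trigonometric Anosov diffeomorphisms of $\T^2$.
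\end{theorem}

We pass from families to sets by a standard fact.

\begin{lemma}[Stratification]\label{l:STRAT}
Let $Z$ be the common zero set of any collection of real analytic functions on an open set $O\subset\R^p$. Then $Z$ is a union of connected real analytic submanifolds which is locally finite in $O$.
\end{lemma}

\begin{proof}
The ring of real analytic functions near a compact cube is Noetherian \cite{Fri}. So $Z$ is locally the zero set of finitely many of the functions. It is thus a semianalytic subset of $O$, and such sets admit locally finite analytic stratifications \cite[\S2]{BM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:INF}]
Write $d_T(z)=\sum_ja_j(T)z^j$. Each $a_j$ is a polynomial in the traces, and so it is real analytic on $\cA_{M,r}$ by \eqref{e:TRACE}. In the open set of admissible maps, those with at most $N$ resonances form the set $Z=\{a_j=0\text{ for all }j>N\}$. We stratify $Z$ by Lemma \ref{l:STRAT}. A chart of a stratum is a family $T_s$ for which every $t_n$ is a polynomial in $a_1,\dots,a_N$. By Theorem \ref{t:RIGID}, the translation class is locally constant on each stratum, hence constant. Only finitely many strata meet $\mathcal C$. For the second statement we take the union over $M$, $r$, $N$ and over an exhaustion by compact sets.
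\end{proof}

For trigonometric polynomials, this removes the genericity assumption from the result of \cite{Adam}.

\begin{corollary}[Every perturbation creates resonances]\label{c:PERT}
Let $M\in\mathrm{SL}_2(\Z)$ be hyperbolic.
\begin{enumerate}
\item For all $r,N\ge1$ there is a neighborhood of $0$ in $\cP_r$ such that $M+\psi$ has more than $N$ resonances for every non-constant $\psi$ in it.
\item Let $\psi$ be any non-constant trigonometric polynomial. Among the $\epsilon\in\R$ for which $M+\epsilon\psi$ is an Anosov diffeomorphism, all but countably many give infinitely many resonances.
\end{enumerate}
\end{corollary}

\begin{proof}
The number $\max_{k\ne0}|c_k|$ depends only on the translation class. On a small closed ball in $\cP_r$, it takes finitely many values on the maps with at most $N$ resonances. This gives (i). The same invariant shows that a translation class contains $M+\epsilon\psi$ for at most two values of $\epsilon$, which gives (ii).
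\end{proof}

\begin{remark}
Some restrictions on the maps are needed. There are real analytic Anosov diffeomorphisms of $\T^2$ with $d_T(z)=1-z$ which are not smoothly conjugate to a linear map \cite[Theorem 1.3]{SBJ2}. On $\T^2\times\T^2$, a skew product $(x,y)\mapsto(M_1x,M_2y+\chi(x))$ has $d_T(z)=1-z$ for every trigonometric polynomial $\chi$, so admissibility cannot be dropped. The affine maps form one exceptional class in Theorem \ref{t:INF} for each hyperbolic $M\in\mathrm{SL}_2(\Z)$. We do not know whether there is any other. The proof also gives no rate for the growth of the number of resonances in large discs.
\end{remark}

\section{The resonances determine the map}\label{s:HEAR}

\begin{theorem}[Spectral rigidity]\label{t:HEAR}
Let $d\ge2$, let $M\in\mathrm{GL}_d(\Z)$ be hyperbolic and let $r\ge1$.
\begin{enumerate}
\item In a compact set of admissible maps in $\cA_{M,r}$, the maps with prescribed resonances lie in finitely many translation classes.
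\item There is a meagre set $\mathcal E\subset\cA_{M,r}$ of Lebesgue measure zero with the following property. Let $\psi\in\cA_{M,r}\setminus\mathcal E$, and let $T'$ be any trigonometric Anosov diffeomorphism of $\T^d$ with the same resonances as $T=M+\psi$. Then $T'=L\circ T\circ L^{-1}$ for an affine diffeomorphism $L$ of $\T^d$.
\end{enumerate}
\end{theorem}

For (ii) we work with the \emph{full family} through a point $\psi_0\in\cA_{M,r}$,
\[
T_s=M+\psi_s,\qquad\psi_s\dfn\psi_0+s,\qquad s\in\cP_r\cong\R^p .
\]
Its set of frequencies $S$ contains $\be_a$ and $\be_a+\be_b$ for all $a\ne b$. We first show that its periodic points move independently. Then Lemma \ref{l:SEP} attaches to a long orbit of $T_s$ an orbit of any isospectral family, and the two orbits are related by a linear map. This linear map produces the conjugacy.

\begin{lemma}[Independence of the periodic points]\label{l:INDEP}
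For the full family, the coordinates of the germs $u(x)$, where $x$ runs through all periodic points of $T$, are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
Suppose that $\sum_{x\in X}q_x\cdot u(x)=0$, where $X$ is a finite union of periodic orbits and $q_x\in\Q^d$. We use the notation of \eqref{e:ORBIT} for all of $X$ at once, so that $q\cdot\hat u=0$. Let $v_1,\dots,v_m$ be a basis of the additive group generated by the coordinates of $\hat u$. By \eqref{e:ORBIT}, the $v_j$ lie in $\CC(s,e(v_1),\dots,e(v_m))$. By \eqref{e:AX}, the germs $s_1,\dots,s_p,e(v_1),\dots,e(v_m)$ are then algebraically independent.

We differentiate \eqref{e:ORBIT} in the direction of a constant map $\chi\in\R^d\subset\cP_r$. With $\hat\chi\dfn(\chi)_{x\in X}$, this gives $(A-\D_{\hat x+\hat u}\Psi_s)\,\partial_\chi\hat u=\hat\chi$. Hence
\[
q\cdot\adj\left(A-\D_{\hat x+\hat u}\Psi_s\right)\hat\chi=0,
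\]
where $\adj$ denotes the adjugate matrix. The left-hand side is a polynomial in $s$ and the $e(v_j)^{\pm1}$. By algebraic independence we may replace each $e(v_j)$ by $1$. So $q\cdot\adj(A-\D_{\hat x}\Psi)\hat\chi=0$ for every $\psi\in\cP_r$. The homogeneous part of degree $d|X|-1$ in $\psi$ gives
\begin{equation}\label{e:ADJ}
\sum_{x\in X}\big(q_x\cdot\adj(\D_x\psi)\chi\big)\prod_{x'\in X\setminus\{x\}}p_{x'}(\psi)=0,\qquad p_x(\psi)\dfn\det\D_x\psi .
\end{equation}

The linear map $\psi\mapsto\D_x\psi$ is onto the $d\times d$ matrices, so the polynomial $p_x$ is irreducible. The kernel of this map is the space of translations of $\cP_r$ which preserve $p_x$. Suppose that $p_x$ and $p_{x'}$ are proportional. Then the two kernels agree. So there is a matrix $C$ with $\nabla f(x')=C\,\nabla f(x)$ for all scalar trigonometric polynomials $f$ of degree at most $r$. This means $Ck=e(k\cdot(x'-x))\,k$ for all $k\in S$. The eigenvalues belonging to $\be_a$, $\be_b$ and $\be_a+\be_b$ must coincide, and the third is the product of the first two. So they equal $1$, and $x'=x$ in $\T^d$.

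Now \eqref{e:ADJ} shows that $p_x$, of degree $d$, divides $q_x\cdot\adj(\D_x\psi)\chi$, which has degree at most $d-1$. The latter therefore vanishes for all $\psi$ and $\chi$. Hence $q_x=0$.
\end{proof}

\begin{proposition}[Isospectral families are conjugate]\label{p:ISO}
Let $T_s$ be the full family, and let $T'_s=M'+\psi'_s$ be a family on $\T^d$ with the same parameter $s$, of any degree. Suppose that $t_n(T'_s)=t_n(T_s)$ for all $n$. Then $T'_0$ and $T_0$ are conjugate by an affine diffeomorphism of $\T^d$.
\end{proposition}

\begin{proof}
Objects belonging to $T'_s$ carry a prime. We apply Section \ref{s:GERMS} with $F_0$ generated by the coefficients of both families, and with $V$ built from the periodic points of both.

\smallskip
\emph{Step 1: Matching two orbits.} For a periodic orbit $\gamma$ of $T$, let $E_\gamma\subset V/V_0$ be spanned by the classes of the coordinates of $u(x)$, $x\in\gamma$. The space $V_0$ has finite dimension. So its intersection with the span of the germs in Lemma \ref{l:INDEP} involves only finitely many orbits. We call all other orbits \emph{regular}. For a regular orbit $\gamma$ of minimal period $n$, that lemma shows that $\dim E_\gamma=dn$, and that $E_\gamma\cap E_{\tilde\gamma}=0$ for every other orbit $\tilde\gamma$ of $T$.

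Let $x\in\gamma$. We claim that $E(\Delta_n(x))=E_\gamma$. Indeed, write
\[
\det\big(1-(M+\D_{Y_{n-1}}\psi)\cdots(M+\D_{Y_0}\psi)\big)=\sum_{K\in\Z^{dn}}b_K(\psi)\,e(K\cdot Y)
\]
with polynomials $b_K$. The part of degree $dn$ in $\psi$ is $\pm\prod_i\det\D_{Y_i}\psi$. Evaluating it at $\psi(y)=(\sin2\pi y_a)_{1\le a\le d}$ shows that $b_K\ne0$ for all $K\in\{\pm1\}^{dn}$. These vectors span $\Q^{dn}$, and the classes of the $K\cdot\hat u$ are distinct. The claim follows.

We now apply Lemma \ref{l:SEP} to the identity $t_n-t_n'=0$ and the space $E_\gamma$. It gives
\begin{equation}\label{e:MATCH}
\frac n{\Delta_n(x)}=\sum_{\substack{T'^nx'=x'\\E(\Delta'_n(x'))=E_\gamma}}\frac1{\Delta'_n(x')} .
\end{equation}
Fix a regular $\gamma$ with $n\ge3$, and a point $x'$ occurring on the right. The classes of the $dn$ coordinates of $\hat u'$ span a space containing $E_\gamma$. So they form a basis of $E_\gamma$, and
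\[
\hat u'-Q\hat u\in V_0^{dn}\qquad\text{for some }Q\in\mathrm{GL}_{dn}(\Q).
\]
We lift $x$ and $x'$ to $\R^d$, and we use the lifts $x_i=T^ix$ and $x_i'=T'^ix'$ for $0\le i<n$. Then $y\dfn\hat x+\hat u$ and $y'\dfn\hat x'+\hat u'$ satisfy $y'=Qy+b$ with $b\in(\R+V_0)^{dn}$.

\smallskip
\emph{Step 2: The matrix $Q$ acts point by point.} Put $R\dfn A'QA^{-1}$. By \eqref{e:ORBIT} for both families, the entries of $\Psi'_s(Qy+b)-R\Psi_s(y)$ lie in $F$. They are $F$-linear combinations of germs $e(K\cdot y)$ with $K\in\Q^{dn}$, and these germs are linearly independent over $F$. Hence
\begin{equation}\label{e:FREE}
\Psi'_s(QY+b)-R\Psi_s(Y)\quad\text{does not depend on }Y\in\R^{dn}.
\end{equation}

We view $\Q^{dn}$ as a sum of $n$ blocks $\Q^d$, and we let $H_j$ be the image of the $j$-th block under $Q^{\mathsf T}$. The frequencies of the first term in \eqref{e:FREE} lie in $\bigcup_jH_j$. Those of the second term include the vectors $\be_a$, $\be_b$ and $\be_a+\be_b$ of each block. Since the sum of the $H_j$ is direct, $\be_a$ and $\be_b$ must lie in the same $H_j$. So each block is one of the $H_j$. That is,
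\[
(QY)_j=Q_jY_{\sigma(j)}
\]
for a permutation $\sigma$ of $\Z/n$ and matrices $Q_j\in\mathrm{GL}_d(\Q)$.

The $j$-th block row of \eqref{e:FREE} now gives $R_{ji}c_k=0$ for $i\ne\sigma(j)$ and $k\in S$. As $c_k(s)$ ranges over an open set, $R_{ji}=0$. With $R_j\dfn R_{j\sigma(j)}$, the identity $A'Q=RA$ becomes
\[
Q_{j+1}Y_{\sigma(j+1)}-M'Q_jY_{\sigma(j)}=R_j\left(Y_{\sigma(j)+1}-MY_{\sigma(j)}\right).
\]
Therefore $\sigma(j+1)=\sigma(j)+1$, $R_j=Q_{j+1}$ and $M'Q_j=Q_{j+1}M$. Had we started from a suitable point $x'$ of the same orbit, $\sigma$ would be the identity, and we assume this.

Put $L_j(Y)\dfn Q_jY+b_j$ for $Y\in\R^d$. By \eqref{e:FREE}, the map $T'_s\circ L_j-L_{j+1}\circ T_s$ is constant on $\R^d$. For $j=0,1$ it vanishes at $y_j$. So, for small real $s$,
\begin{equation}\label{e:TWO}
T'_s=L_1\circ T_s\circ L_0^{-1}=L_2\circ T_s\circ L_1^{-1}\qquad\text{on }\R^d .
\end{equation}

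\smallskip
\emph{Step 3: The full family has no symmetry.} Write $L_0^{-1}L_1(Y)=BY+\beta$, and let $\tilde B$ be the linear part of $L_1^{-1}L_2$. The matrices $B$ and $\tilde B$ are rational and independent of $s$, and $\beta$ is a vector of real germs. By \eqref{e:TWO}, the map $\psi_s(BY+\beta)-\tilde B\psi_s(Y)$ is affine. It is bounded, hence constant. So $B^{\mathsf T}$ permutes $S$, and
\[
e(k\cdot\beta)\,c_k=\tilde B\,c_{B^{\mathsf T}k}\qquad\text{for }k\in S .
\]
In particular $|c_k|=|\tilde Bc_{B^{\mathsf T}k}|$ for real $s$. Apart from $c_{-k}=\overline{c_k}$, the coefficients vary independently. Thus $B^{\mathsf T}k=\pm k$ for each $k\in S$, and the vectors $\be_a+\be_b$ show that $B=\pm1$.

If $B=-1$, then $c\wedge\tilde B\bar c=0$ for all $c$ in an open subset of $\CC^d$. This polynomial identity in $(c,\bar c)$ gives $c\wedge\tilde Bc'=0$ for all $c$, $c'$, which is impossible for $d\ge2$. So $B=1$. Then $\tilde B$ has an open set of eigenvectors and is a scalar, equal to $e(k\cdot\beta)$ for every $k\in S$. Taking $k=\be_a,\be_b,\be_a+\be_b$, we find $\beta\in\Z^d$.

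Thus $T_s'=L_0\circ(T_s+\beta)\circ L_0^{-1}$ on $\R^d$. Comparing frequencies gives $S\subset Q_0^{\mathsf T}\Z^d$, so $Q_0^{-1}$ is an integer matrix. Hence $L_0^{-1}$ induces an affine covering $\pi_s\colon\T^d\to\T^d$, continuous in $s$, with $\pi_s\circ T'_s=T_s\circ\pi_s$.

\smallskip
\emph{Step 4: The covering has degree one.} Let $G\subset\T^d$ be the kernel of $Q_0^{-1}$. It is a finite group preserved by $M'$. Choose a new regular orbit $\gamma$ whose minimal period $n$ is such that $M'^n$ is the identity on $G$. If $T'^nx'=x'$, then $\pi_s(h_s'(x'))=h_s(\pi_0x')$, since non-degenerate periodic points have a unique continuation. Hence $\Delta'_n(x')=\Delta_n(\pi_0x')$. So \eqref{e:MATCH} says that exactly $n$ fixed points of $T'^n$ lie over $\gamma$. The set of these points is invariant under $T'$ and under translation by $G$. Its cardinality is therefore a multiple of $n|G|$. We conclude that $G$ is trivial, and $\pi_0$ is an affine diffeomorphism.
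\end{proof}

\begin{proof}[Proof of Theorem \ref{t:HEAR}]
For (i), we stratify the set of admissible maps with prescribed values of all $t_n$. The traces are constant on each stratum, and we conclude by Theorem \ref{t:RIGID} as in the proof of Theorem \ref{t:INF}.

For (ii), fix $M'$ and $r'$, and apply Lemma \ref{l:STRAT} to
\[
Z\dfn\left\{(\psi,\psi')\in\cA_{M,r}\times\cA_{M',r'}\ \middle|\ t_n(M+\psi)=t_n(M'+\psi')\text{ for all }n\right\}.
\]
Consider the critical values of the projection $(\psi,\psi')\mapsto\psi$ restricted to a stratum. They form a $\sigma$-compact set, which has measure zero by Sard's theorem and is therefore meagre. Let $\mathcal E$ be the countable union of these sets over all strata and all $M'$, $r'$.

Let $\psi\notin\mathcal E$ and $(\psi,\psi')\in Z$. On the stratum through this point, the projection is a submersion at $(\psi,\psi')$. It has a real analytic local section $s\mapsto(\psi+s,\psi'_s)$ with $\psi_0'=\psi'$. Proposition \ref{p:ISO} gives the result.
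\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}

We prove the two facts on maps of $\T^2$ which were used in Proposition \ref{p:MOTION}. The first is related to Nishimura's work on automorphisms of $\CC^2$ preserving the coordinate axes.

\begin{lemma}[Degenerate Jacobians]\label{l:TOP}
Let $M\in\mathrm{SL}_2(\Z)$, let $\psi\in\cP_r$ have the set of frequencies $S\ne\emptyset$, and put $J\dfn\det(M+\D\psi)$.
\begin{enumerate}
\item Let $\nu\in\R^2$ be orthogonal to all frequencies of $J$, and suppose that $q\dfn\max_{k\in S}k\cdot\nu>0$. Then the maximum is attained at a single $k\in S$, and $c_k\in\CC Mk^\perp$.
\item If $J$ is constant, then $S\subset\Z\kappa$ for some primitive $\kappa\in\Z^2$, and $c_k\in\CC M\kappa^\perp$ for all $k\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\{f,g\}\dfn\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$.

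(i) Give $e(j\cdot x)$ the weight $j\cdot\nu$, and let $(f_1,f_2)$ be the part of $\psi$ of weight $q$. The part of $J$ of weight $2q$ is $\{f_1,f_2\}$, so it vanishes. Since $\partial_\nu f_a=2\pi iqf_a$, this gives $f_1\,\mathrm df_2=f_2\,\mathrm df_1$. So $(f_1,f_2)$ takes its values in a complex line $\CC v$.

Choose complex linear forms $\alpha_0$ and $\beta_0\neq0$ on $\CC^2$ with $\alpha_0(v)=1$ and $\beta_0(v)=0$. Put $\alpha\dfn\alpha_0\circ M$, $\beta\dfn\beta_0\circ M$, $f\dfn\alpha_0\circ\psi$ and $g\dfn\beta_0\circ\psi$. All terms of $g$ have weight less than $q$. For a constant $c$ we have $\{\alpha+f,\beta+g\}=cJ$. Hence all terms of
\[
\{f,\beta+g\}=cJ-\{\alpha,\beta\}-\{\alpha,g\}
\]
have weight less than $q$.

Let $k$ be an extreme point of the set of maximizers in $S$. Choose $\nu'$ close to $\nu$ such that $k\cdot\nu'>j\cdot\nu'$ for every other exponent $j$ of $f$ and for every exponent $j$ of $\{f,\beta+g\}$. Consider the torus $\T^2-i\rho\nu'$ as $\rho\to\infty$. On it, $\{f,\beta+g\}/f$ tends to $0$ uniformly. For large $\rho$ we also have $f=\alpha_0(c_k)\,e(k\cdot x)\exp\lambda(x)$ there, with a periodic function $\lambda$. So
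\[
\{f,\beta+g\}/f=\{2\pi i\,k\cdot x+\lambda,\ \beta+g\}.
\]
The mean of the right-hand side over the torus is the constant $2\pi i\{k\cdot x,\beta\}$, because the other terms are sums of derivatives of periodic functions. This constant must vanish, which says that $\beta(k^\perp)=0$. The conditions $\beta(k^\perp)=0$ and $k\cdot\nu=q$ determine $k$, so the maximizer is unique. Finally $\beta_0(Mk^\perp)=0$, so $Mk^\perp$ spans $\CC v$.

(ii) If $S$ spanned $\R^2$, its convex hull would be a polygon with $0$ in its interior. The outer normal $\nu$ of an edge would contradict (i). So $\psi(x)=\chi(\kappa\cdot x)$, and $J=1+\kappa\cdot M^{-1}\chi'(\kappa\cdot x)$. This is constant only if $\kappa\cdot M^{-1}c_k=0$ for all $k\in S$.
\end{proof}

The second fact is a discrete form of Klingenberg's theorem \cite{Kli} that Anosov geodesic flows have no conjugate points.

\begin{lemma}[No conjugate points]\label{l:TWIST}
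Let $T$ be an Anosov diffeomorphism of $\T^2$ with linear part $M\in\mathrm{SL}_2(\Z)$. Suppose that $\D_xT=M(1+g(x)\,\kappa^\perp\kappa^{\mathsf T})$ with $\kappa\in\Z^2\setminus\{0\}$ and $g\colon\T^2\to\R$ continuous. Then $\kappa\cdot\D_xT^j\kappa^\perp\ne0$ for all $x\in\T^2$ and $j\ge1$.
\end{lemma}

\begin{proof}
We describe lines by their angle with $\kappa^\perp$, modulo $\pi$. The action of the shear $1+g(x)\kappa^\perp\kappa^{\mathsf T}$ on lines lifts to an increasing homeomorphism of $\R$ which fixes $\pi\Z$ pointwise. Let $\theta\colon\R^2\to\R$ be a continuous angle of the unstable direction. Composing with a suitable lift of the action of $M$, we get increasing homeomorphisms $G_x$ of $\R$ which lift the action of $\D_xT$. They are periodic in $x$, commute with the translation by $\pi$, and satisfy
\[
\theta(Tx)=G_x(\theta(x)),\qquad G_x(0)=\omega .
\]
Here $\omega$ does not depend on $x$, and $\omega\ne0$ by \eqref{e:IRR}. Reversing the angles if necessary, we assume $\omega>0$. The homomorphism $\Z^2\ni m\mapsto\theta(x+m)-\theta(x)$ is $M$-invariant, hence zero. So $\theta$ is a function on $\T^2$. Subtracting a multiple of $\pi$, we assume $0\le\min\theta<\pi$.

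If $\theta(x)\ge\pi$, then $\theta(T^jx)\ge\pi+\omega$ for all $j\ge1$. If such an $x$ existed, the open set $\{\pi<\theta<\pi+\omega\}$ would be non-empty and would contain no periodic point. Hence $0\le\theta<\pi$ everywhere.

The line through $\D_xT^j\kappa^\perp$ has the angle $\theta_j\dfn G_{T^{j-1}x}\circ\dots\circ G_x(0)$. By monotonicity and induction, $0<\omega\le\theta_j\le\theta(T^jx)<\pi$ for all $j\ge1$.
\end{proof}

\end{document}
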